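\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sm}{Sm}
\newcommand{\mF}{{\mathbb F}}
\newcommand{\mG}{{\mathbb G}}
\newcommand{\mS}{{\mathbb S}}
\newcommand{\mZ}{{\mathbb Z}}
\newcommand{\Fc}{{\mathcal F}}
\newcommand{\Gc}{{\mathcal G}}
\newcommand{\Hc}{{\mathcal H}}
\newcommand{\Vc}{{\mathcal V}}
\newcommand{\SH}{{\mathcal{SH}}}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\sm}{\wedge}
\newcommand{\tensor}{\otimes}
\newcommand{\upi}{{\underline\pi}}
\newcommand{\td}[1]{\langle #1\rangle}
\renewcommand{\to}{\longrightarrow}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
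\newtheorem{defn}[equation]{Definition}
\newtheorem{eg}[equation]{Example}
\newtheorem{construction}[equation]{Construction}

\begin{document}

\title[Power operations and the motivic Whitehead conjecture]
{Equivariant power operations\\ and the motivic Whitehead conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The layers of the mod~$p$ symmetric product filtration of the sphere spectrum are Steinberg summands of classifying spaces. The mod~$p$ Whitehead conjecture, a theorem of Kuhn and Priddy, says that these summands form a resolution. We prove the motivic counterpart, over a base on which $p$ is invertible and in the presence of a finite group action. Over a perfect field the resolution builds mod~$p$ motivic cohomology out of geometric classifying spaces, and its first step is a motivic Kahn--Priddy theorem. The proof involves no homology calculation. It rests on an identity for the $p$-th power operation in equivariant cohomotopy, applied to all elementary abelian $p$-groups together.
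\end{abstract}

\maketitle

\section*{Introduction}

The symmetric products of spheres form spectra $Sp^n$ that lead from the sphere spectrum to the integral Eilenberg--Mac\,Lane spectrum. We fix a prime~$p$ and localize at it. Dividing $Sp^{p^n}$ by the $p$-fold diagonal copy of $Sp^{p^{n-1}}$ gives a tower
\[ \mS\ =\ D(0)\ \to\ D(1)\ \to\ D(2)\ \to\ \cdots \]
with colimit $H\mF_p$. Mitchell and Priddy~\cite{MP} identified $D(n)/D(n-1)$ with the $n$-fold suspension of the Steinberg summand $M(n)$ of $\Sigma^\infty_+B(\mZ/p)^n$. The central theorem about these filtrations is G.\,W.\,Whitehead's conjecture, proved by Kuhn~\cite{Ku1} for $p=2$ and by Kuhn and Priddy~\cite{KP} in general. In its mod~$p$ form~\cite{KMP,KP} it says that the sequence
\[ \cdots\ \to\ M(2)\ \to\ M(1)\ \to\ M(0)\ \to\ H\mF_p \]
is exact on homotopy groups. Exactness at $M(0)$ is a form of the Kahn--Priddy theorem~\cite{KaP}.

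Schwede~\cite{Sch} began the study of the filtration in the presence of group actions. He described the zeroth equivariant homotopy groups of $Sp^n$, for all compact Lie groups together, by a single relation involving a transfer. Hausmann~\cite{Ha} calculated the higher groups rationally for finite groups, and Sankar~\cite{Sa} extended the theorem of Mitchell and Priddy to finite $p$-groups. Symmetric products are equally basic in motivic homotopy theory, where Voevodsky~\cite{Vo} used them to relate the sphere spectrum to motivic cohomology. Lin's theorem has a motivic version, due to Gregersen and Rognes~\cite{GR}. To our knowledge no motivic version of Whitehead's conjecture, or even of the Kahn--Priddy theorem, has been available. The proofs in~\cite{Ku1,KP,Ku2} show that a self-map of an infinite loop space is an equivalence by calculating its effect on homology, and the tools for that calculation are missing in algebraic geometry.

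This paper shows that the equivariant point of view removes the difficulty. We let $G$ be a finite group and $S$ an affine noetherian scheme of finite dimension on which $p\cdot|G|$ is invertible. In Construction~\ref{con-tower} we define a tower of $p$-local motivic $G$-spectra $D(n)$ over~$S$ that starts with the sphere spectrum. Its layers are $\Sigma^nM(n)$, where $M(n)$ is now the Steinberg summand of the geometric classifying space $B_G(\mZ/p)^n$. Our main result, Theorem~\ref{thm-main}, contains the following.\medskip

{\bf Theorem A.} {\em For every compact pointed motivic $G$-space $X$ the complex of groups of stable maps
\[ \cdots\ \to\ [X,M(2)]\ \to\ [X,M(1)]\ \to\ [X,M(0)] \]
is exact at $[X,M(n)]$ for all $n\geq 1$. If $X$ is a simplicial suspension, then the last map is surjective.}\medskip

Over a field we identify what is being resolved, see Theorem~\ref{thm-field}. For odd $p$ the next statement refers to the summands on which $\td{-1}$ acts as the identity. This is no restriction if $-1$ is a sum of squares.\medskip

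{\bf Theorem B.} {\em Let $G$ be trivial and let the base be a perfect field of characteristic different from~$p$. Then the cokernel of the last map in Theorem~A is $\tilde H^0(X;\mF_p)$, and the colimit of the spectra $D(n)$ is the mod~$p$ motivic cohomology spectrum. The map
\[ \pi_{a,b}D(n)\ \to\ \pi_{a,b}D(n+1) \]
is zero for all $n\geq0$, $b\geq 0$ and $(a,b)\neq(0,0)$.}\medskip

The first step can be sharpened to a motivic Kahn--Priddy theorem. Over such a field, the transfer from the reduced suspension spectrum of the geometric classifying space of $\mZ/p$ is $p$-locally onto $\pi_{a,b}(\mS)$ for all $a>b\geq 0$, see Example~\ref{eg-KP}. The proof of Theorem~A also works for genuine equivariant spectra and all compact Lie groups. There it continues the mod~$p$ form of Schwede's relation to a projective resolution of global functors, see Example~\ref{eg-global}.

The idea of the proof is as follows. A stable map into the classifying space of an elementary abelian group $V$ is a ``free'' class in $V$-equivariant cohomotopy, and transfers become restrictions. The $p$-th power of a free class is equivariant for $\mZ/p\oplus V$, and its failure to be free can be written down exactly. The free part of the power then produces a boundary for every cycle, by the standard relation among apartments in the Steinberg module. For $V=0$ this is a version of Segal's proof~\cite{Se} of the Kahn--Priddy theorem. The free part plays the role of the James--Hopf maps, whose use as contracting homotopies is due to Kuhn~\cite{Ku1}. The motivic foundations that we need are due to Voevodsky, Hoyois, Gepner--Heller and Bachmann.

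We point out two limits of the results. We define the motivic tower through classifying spaces and do not compare it with Voevodsky's geometric symmetric powers. And we treat the integral filtration only at its first stage.

\section{Equivariant motivic spectra}\label{sec-motivic}

In this section we state the properties of equivariant motivic spectra that enter the proof, and we derive a special case of tom\,Dieck's splitting.

We keep $p$, $G$ and $S$ as in the introduction; all groups act trivially on~$S$. A {\em vector space} is a finite dimensional $\mF_p$-vector space, viewed as a constant group. For a vector space $V$ we let $\Sm^V$ be the category of smooth quasi-projective $S$-schemes with an action of $G\times V$. We write $\Hc^V$, $\Hc^V_\bullet$ and $\SH^V$ for the associated $\infty$-categories of motivic spaces, pointed motivic spaces and motivic spectra~\cite{Ho}, and we omit the superscript for $V=0$. Schemes are compact objects, $\Sigma^\infty$ preserves compactness, and $\SH^V$ is compactly generated. We write $[-,-]^V$ for homotopy classes of maps in $\SH^V$, usually suppressing $\Sigma^\infty$.

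\begin{defn}
A {\em family} in $V$ is a non-empty set $\Fc$ of subspaces that is closed under passage to subspaces. A scheme $U\in\Sm^V$ has {\em isotropy in $\Fc$} if $U^K=\emptyset$ for all subspaces $K\notin\Fc$. The {\em universal space} $E\Fc$ is the presheaf on $\Sm^V$ whose value is a point on schemes with isotropy in $\Fc$, and empty on all others.
\end{defn}

This presheaf is a motivic space~\cite[Sec.\,3]{GH}. It is the sifted colimit of the schemes with isotropy in $\Fc$, and $E\Fc\times E\Fc'=E(\Fc\cap\Fc')$. The space of maps from any motivic space to $E\Fc$ is empty or contractible. So all diagrams of unpointed motivic spaces that end in a universal space commute, and we use this without further mention.

We write $EV$ for the universal space of the family $\{0\}$, and call a scheme {\em free} if it has isotropy in $\{0\}$. The {\em geometric classifying space} $B_GV\in\Hc$ is the colimit of the quotients $U/V$ of the free schemes. For a subspace $K\ne0$ we let $E[K]$ be the universal space of the family of subspaces that do not contain $K$, and we let $\tilde E[K]$ be the cofiber of $E[K]_+\to S^0$.

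We use the following four results.
\begin{enumerate}[(A)]
\item {\em Restriction} \cite{Ho,GH}. For a linear map $\alpha:W\to V$, restriction of the action extends to colimit preserving symmetric monoidal functors $\alpha^*$ on motivic spaces and spectra, functorially in $\alpha$. In particular, objects of $\Hc_\bullet$ or $\SH$ can be given the trivial $V$-action.

\item {\em Geometric fixed points} \cite[Sec.\,4]{GH}. For a subspace $K\neq0$, the functor $U\mapsto U^K$ extends to colimit preserving symmetric monoidal functors $\Phi^K:\Hc^V\to\Hc^{V/K}$ and $\Phi^K:\SH^V\to\SH^{V/K}$, compatible with $\Sigma^\infty_+$. For $X\in\SH$ and $Y\in\SH^V$ the functor $\Phi^K$ induces an isomorphism
\[ [X,\tilde E[K]\sm Y]^V\ \cong\ [X,\Phi^KY]^{V/K}\ . \]

\item {\em The Adams isomorphism} \cite[Sec.\,6]{GH}. The trivial action functor has a colimit preserving right adjoint $(-)^V:\SH^V\to\SH$. For free $U$ there is a natural equivalence $(\Sigma^\infty_+U)^V\simeq\Sigma^\infty_+(U/V)$. Hence
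\[ \bA(V)\ :=\ (\Sigma^\infty_+EV)^V\ \simeq\ \Sigma^\infty_+B_GV\ . \]

\item {\em Norms}. We set $C=\mF_p$. For $U\in\Sm^V$ we let $C$ permute the factors of $U^{\times p}$ cyclically, and we let $G\times V$ act diagonally. This functor $\Sm^V\to\Sm^{C\oplus V}$ extends to symmetric monoidal functors $N$ on motivic spaces, pointed motivic spaces and motivic spectra. They preserve sifted colimits and commute with $(-)_+$ and $\Sigma^\infty$. See \cite[Sec.\,5]{De} for the unstable construction and \cite{Ba} for the stable one, which follows \cite[Sec.\,3,\,4]{BH}.
\end{enumerate}
A symmetric monoidal functor on $\Hc_\bullet^V$ or $\SH^V$ that preserves sifted colimits is determined by its restriction to the pointed schemes $U_+$; for the stable case see \cite[Lemma~4.1]{BH}. So identities between composites of the functors in (A), (B) and~(D) can be checked on schemes.

\begin{construction}\label{con-R}
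We fix a pointed motivic $G$-space $X$. For a family $\Fc$ in $V$ we set
\[ R(\Fc)\ =\ [X,E\Fc_+]^V\qquad\text{and}\qquad A(V)\ =\ [X,EV_+]^V\ =\ [X,\bA(V)]\ . \]
An inclusion $\Fc\subseteq\Fc'$ induces a map $R(\Fc)\to R(\Fc')$, which we suppress from the notation. A linear map $\alpha:W\to V$ induces $\alpha^*:R(\Fc)\to R(\alpha^{-1}\Fc)$, where $\alpha^{-1}\Fc$ consists of the subspaces whose image lies in $\Fc$. For the inclusion of a subspace we write $x|_W$ instead of $\alpha^*x$. If $\alpha$ is injective, we obtain $\alpha^*:A(V)\to A(W)$. Finally, the reduced diagonal of $X$ gives products
\[ R(\Fc)\times R(\Fc')\ \to\ R(\Fc\cap\Fc') \]
that commute with restriction.
\end{construction}

We let $\Gc_V$ be the family of subspaces of $C\oplus V$ that intersect $V$ trivially. Its non-zero members are the lines $\Gamma_v$ spanned by the vectors $(1,v)$, for $v\in V$. The line $\Gamma_v$ is the kernel of the retraction
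\[ q_v\ :\ C\oplus V\ \to\ V\ ,\qquad q_v(a,w)\ =\ w-av\ . \]

\begin{prop}\label{prop-split}
The map
\[ A(C\oplus V)\ \oplus\ \bigoplus_{v\in V}A(V)\ \to\ R(\Gc_V)\ ,\qquad (y,(x_v))\ \longmapsto\ y+\sum_{v\in V}q_v^*x_v \]
is an isomorphism. The component $x_v$ of a class is its image under $\Phi^{\Gamma_v}$.
\end{prop}
\begin{proof}
We identify $(C\oplus V)/\Gamma_v$ with $V$ via $q_v$, and consider a family $\Fc\subseteq\Gc_V$. If $\Gamma_v\notin\Fc$, then $\Phi^{\Gamma_v}E\Fc$ is empty.

Now we suppose that $\Gamma_v\in\Fc$. Then $\Phi^{\Gamma_v}E\Fc$ is a colimit of free $V$-schemes, so it maps to $EV$. It receives a map from $\Phi^{\Gamma_v}q_v^*EV=EV$. Its diagonal is an equivalence because $\Phi^{\Gamma_v}$ preserves products. Hence $\Phi^{\Gamma_v}E\Fc\simeq EV$, and we obtain a map $\Phi^{\Gamma_v}:R(\Fc)\to A(V)$ with section $q_v^*$.

The family $\Fc'=\Fc-\{\Gamma_v\}$ satisfies $E\Fc'=E[\Gamma_v]\times E\Fc$, so there is a cofiber sequence
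\[ E\Fc'_+\ \to\ E\Fc_+\ \to\ \tilde E[\Gamma_v]\sm E\Fc_+\ . \]
By (B), the second map induces $\Phi^{\Gamma_v}:R(\Fc)\to A(V)$. This map is split surjective, both for $X$ and for its suspension. The long exact sequence thus gives $R(\Fc)=R(\Fc')\oplus q_v^*A(V)$. Both claims follow by removing the lines from $\Gc_V$ one at a time.
\end{proof}

\section{Steinberg complexes}

In this section we define the tower, and we reduce the exactness of its complex of layers to the construction of certain classes with prescribed restrictions.

We let $V$ be a vector space of dimension~$n$. We let $T(V)$ be the nerve of the poset of subspaces of $V$, modulo the chains that do not contain both $0$ and $V$. Its $n$-cells are the complete flags. By the Solomon--Tits theorem~\cite{So} it is a wedge of $n$-spheres, and the {\em Steinberg module} is $\St(V)=\tilde H_n(T(V);\mZ_{(p)})$. A basis of $V$ determines the {\em apartment}
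\[ [v_1,\dots,v_n]\ =\ \sum_{\sigma\in\Sigma_n}\sgn(\sigma)\cdot\big(0\subset\td{v_{\sigma(n)}}\subset\td{v_{\sigma(n-1)},v_{\sigma(n)}}\subset\dots\subset V\big) \]
in $\St(V)$, which only depends on the lines $\td{v_i}$. For linearly dependent vectors we interpret the symbol as zero.

We need two classical facts. First, given a complete flag, the apartments in which this flag is the term for $\sigma=1$ form a basis of $\St(V)$, see~\cite{So}. This basis is permuted freely by a Sylow $p$-subgroup of $GL(V)$, so $\St(V)$ is a projective $\mZ_{(p)}[GL(V)]$-module. Second, all non-zero vectors $v_0,\dots,v_n$ satisfy the relation~\cite[\S3]{LS}
\begin{equation}\label{eq-apartment}
\sum_{i=0}^n\,(-1)^i\,[v_0,\dots,\hat v_i,\dots,v_n]\ =\ 0\ .
\end{equation}

For a hyperplane $W$ we define $\partial_W:\St(V)\to\St(W)$ by keeping only the flags that pass through $W$ and deleting their last term. If $W$ is spanned by the vectors $v_j$ with $j\ne i$, then
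\[ \partial_W[v_1,\dots,v_n]\ =\ (-1)^{i-1}[v_1,\dots,\hat v_i,\dots,v_n]\ . \]
For all other hyperplanes, $\partial_W$ annihilates this apartment.

\begin{defn}
We let $\Vc$ be the category of vector spaces and linear injections, and we let $B$ be a contravariant functor from $\Vc$ to abelian groups. The {\em Steinberg complex} of $B$ consists of the coinvariants
\[ K_n(B)\ =\ (\St(V)\tensor B(V))_{GL(V)}\ , \]
where $V$ is any vector space of dimension $n$, with the differential
\[ d(z\tensor x)\ =\ \sum_{W}\ \partial_Wz\tensor x|_W\ . \]
The sum runs over all hyperplanes. Different choices of $V$ are identified by the rule $\alpha_*z\tensor x=z\tensor\alpha^*x$ for isomorphisms $\alpha$. An element of $B(V)$ is {\em essential} if its restriction to every hyperplane is zero.
\end{defn}

\begin{prop}\label{prop-cycles}
For $n\geq1$ the kernel of $d:K_n(B)\to K_{n-1}(B)$ is generated over $\mZ_{(p)}$ by the elements $[v_1,\dots,v_n]\tensor x$ with $x$ essential.
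\end{prop}
\begin{proof}
The essential elements form the kernel of the restriction map $B(V)\to\bigoplus_WB(W)$. The functor $(\St(V)\tensor-)_{GL(V)}$ is exact, and apartments generate $\St(V)$. So it suffices to show that the maps $\partial_W$ induce an isomorphism
\[ \Big(\St(V)\tensor\bigoplus\nolimits_WB(W)\Big)_{GL(V)}\ \to\ K_{n-1}(B)\ . \]
We fix a hyperplane $W$, with stabilizer $P$. The source is then $(\St(V)\tensor B(W))_P$. The kernel $Q$ of the epimorphism $P\to GL(W)$ acts trivially on $B(W)$, and $\partial_W$ is $Q$-invariant. So we must show that $\partial_W$ identifies $\St(V)_Q$ with $\St(W)$.

We use the basis of $\St(V)$ associated with a flag through $W$. A basis element amounts to a line $\td{v_1}$ not contained in $W$, together with a basis element $[v_2,\dots,v_n]$ of $\St(W)$. The group $Q$ permutes the lines transitively and fixes the second datum, and $\partial_W$ forgets the line. This proves the claim.
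\end{proof}

If $W$ is a hyperplane of $V$ and $v\notin W$, then $q_v$ restricts to an isomorphism
\[ \psi_v\ :\ C\oplus W\ \to\ V\ . \]

\begin{prop}\label{prop-boundary}
Let $V$ have dimension $n$, and let $x\in B(V)$. Suppose that there is an element $y\in B(C\oplus V)$ such that
\[ y|_V\ =\ p^nx\qquad\text{and}\qquad y|_{C\oplus W}\ =\ \sum_{v\notin W}\psi_v^*x \]
for all hyperplanes $W$ of $V$. Then $[v_1,\dots,v_n]\tensor x$ is a boundary for every basis of $V$.
\end{prop}
\begin{proof}
We set $c=(1,0)\in C\oplus V$, and we let $W_i$ be the span of the $v_j$ with $j\neq i$. The isomorphism $\psi_v$ is the identity on $W_i$ and sends $c$ to $-v$. Hence
\begin{align*}
d([c,v_1,\dots,v_n]\tensor y)\ &=\ [v_1,\dots,v_n]\tensor y|_V+\sum_{i=1}^n(-1)^i[c,v_1,\dots,\hat v_i,\dots,v_n]\tensor y|_{C\oplus W_i}\\
&=\ \Big(p^n[v_1,\dots,v_n]+\sum_{i=1}^n\sum_{v\notin W_i}(-1)^i[v,v_1,\dots,\hat v_i,\dots,v_n]\Big)\tensor x\ .
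\end{align*}
The last symbol vanishes for $v\in W_i$, so we may let $v$ run over all $p^n-1$ non-zero vectors. By \eqref{eq-apartment} each of them contributes $-[v_1,\dots,v_n]$. The total is $[v_1,\dots,v_n]\tensor x$.
\end{proof}

\begin{construction}\label{con-tower}
Restriction makes the spectra $\bA(V)$ into a contravariant functor from $\Vc$ to $\SH$, with $\bA(0)=\mS$. Under the Adams isomorphism, restriction to the zero subspace of $C$ becomes the {\em transfer}
\[ \tr\ :\ \Sigma^\infty_+B_GC\ \to\ \mS\ . \]
We let $P_n(V)$ be the nerve of the poset of subspaces of $V$ of dimension at most~$n$, modulo the chains that do not contain~$0$. This is a covariant functor from $\Vc$ to based spaces. We define $D(n)$ as the homotopy coend
\[ D(n)\ =\ \int^{V\in\Vc}P_n(V)\sm\bA(V)_{(p)}\ . \]
Since $P_0(V)=\Vc(0,V)_+$, we have $D(0)=\mS_{(p)}$. We set
\[ M(0)\ =\ D(0)\qquad\text{and}\qquad M(n)\ =\ \Sigma^{-n}D(n)/D(n-1)\ . \]
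The tower provides connecting maps $M(n)\to M(n-1)$. The space $P_1(V)$ is the cofiber of $\{\text{lines in }V\}_+\to S^0$. So $M(1)$ is the spectrum of homotopy orbits of $GL(C)$ on $\bA(C)_{(p)}$, and the first connecting map is induced by the transfer.
\end{construction}

\begin{prop}\label{prop-layers}
For compact $X\in\SH$ the complex $[X,M(\bullet)]$ is isomorphic to the Steinberg complex of the functor $V\mapsto[X,\bA(V)]$. The spectrum $M(n)$ is the summand of $(\Sigma^\infty_+B_G\mF_p^n)_{(p)}$ associated with the projective module $\St(\mF_p^n)$.
\end{prop}
\begin{proof}
We let $V$ have dimension $n$. The value of $P_n/P_{n-1}$ at a vector space is the wedge of the spaces $T(W)$ over its $n$-dimensional subspaces $W$. In other words,
\[ P_n/P_{n-1}\ =\ \Vc(V,-)_+\sm_{GL(V)}T(V)\ . \]
Since $GL(V)$ acts freely on $\Vc(V,-)$, we get $\Sigma^nM(n)\simeq(T(V)\sm\bA(V)_{(p)})_{hGL(V)}$. Mapping out of $X$ commutes with homotopy orbits and with localization. The homotopy orbit spectral sequence is concentrated in homological degree zero, because $\St(V)$ is projective. Hence $[X,M(n)]$ is the $n$-th term of the Steinberg complex.

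The same calculation applies, naturally, to any contravariant functor from $\Vc$ to spectra in place of the mapping spectra $\map(X,\bA(-))$. A class $x\in[X,\bA(V)]$ defines a morphism from $\Sigma^\infty_+\Vc(-,V)$ to $\map(X,\bA(-))$. So it suffices to identify the connecting map for this representable functor. There the tower consists of the suspension spectra of the spaces $P_m(V)$. The connecting map is the cellular boundary, which sends $z\in\St(V)$ to $(-1)^n\sum_W\partial_Wz$. Up to an irrelevant sign, this is the differential~$d$.

Finally, an apartment $z$ generates the projective module $\St(V)$. So there is an idempotent $e\in\mZ_{(p)}[GL(V)]$ such that $z\tensor-$ identifies $eB(V)_{(p)}$ with $K_n(B)$, for all $B$. The apartment also defines a map $\bA(V)_{(p)}\to M(n)$. Its restriction to the image of $e$ induces an isomorphism on $[X,-]$ for all compact $X$, so it is an equivalence.
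\end{proof}

\section{The resolution of the sphere spectrum}

Now we introduce the power operation and prove Theorems A and B. Finite sets are a good guide. If $U$ is a free $V$-set, then $U^{\times p}$ is a $(C\oplus V)$-set. For every $v\in V$, the tuples $(u,vu,\dots,v^{p-1}u)$ form a copy of $U$ that is fixed by the line $\Gamma_v$. The action is free on the complement of these $|V|$ copies. The next construction imitates this decomposition for arbitrary cohomotopy classes.

\begin{construction}
We fix a pointed motivic $G$-space $X$ and use the notation of Construction~\ref{con-R}. There are natural equivalences
\begin{equation}\label{eq-norm}
N(Y)|_{C\oplus W}\ \simeq\ N(Y|_W)\ ,\qquad N(Y)|_V\ \simeq\ Y^{\sm p}\ ,\qquad \Phi^{\Gamma_v}N(Y)\ \simeq\ Y
\end{equation}
for $Y$ in $\Hc^V_\bullet$ or $\SH^V$, all subspaces $W$ and all $v\in V$, and similarly for unpointed spaces. Indeed, on schemes the first two are identities. The third is the projection from $(U^{\times p})^{\Gamma_v}$ to the first factor, which is an isomorphism because $v$ has order dividing~$p$.

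The diagonals of schemes extend to a natural map $\Delta:X\to N(X)$, where $C\oplus V$ acts trivially on the source. Under the three equivalences it turns into $\Delta$, the reduced diagonal and the identity, respectively. If $V$ acts freely on $U$, then $U^{\times p}$ has isotropy in $\Gc_V$. Passing to the sifted colimit gives a map $N(EV)\to E\Gc_V$.

For $x\in A(V)$ we define $P(x)\in R(\Gc_V)$ as the composite
\[ X\ \xrightarrow{\ \Delta\ }\ N(X)\ \xrightarrow{N(x)}\ N(EV_+)\ \to\ (E\Gc_V)_+\ . \]
The equivalences \eqref{eq-norm} show that
\begin{equation}\label{eq-P}
P(x)|_{C\oplus W}\ =\ P(x|_W)\ ,\qquad P(x)|_V\ =\ x^p\ ,\qquad\Phi^{\Gamma_v}P(x)\ =\ x\ .
\end{equation}
By the last relation and Proposition~\ref{prop-split} there is a unique class $s(x)\in A(C\oplus V)$, the {\em free part} of the power, such that
\begin{equation}\label{eq-s}
P(x)\ =\ s(x)\ +\ \sum_{v\in V}q_v^*x\ .
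\end{equation}
The operation $s$ is natural in $X$. It satisfies $s(0)=0$, because $N$ preserves the zero object. It need not be additive.
\end{construction}

\begin{prop}\label{prop-s}
Let $V$ have dimension $n$, let $W$ be a hyperplane, and let $x\in A(V)$. Then
\[ s(x)|_V\ =\ x^p-p^nx\qquad\text{and}\qquad s(x)|_{C\oplus W}\ =\ s(x|_W)-\sum_{v\notin W}\psi_v^*x\ . \]
The first relation also holds for $n=0$.
\end{prop}
\begin{proof}
Every $q_v$ restricts to the identity of $V$, so the first relation is the restriction of \eqref{eq-s} to~$V$. Restricting \eqref{eq-s} to $C\oplus W$ gives
\[ P(x|_W)\ =\ s(x)|_{C\oplus W}\ +\ \sum_{v\notin W}\psi_v^*x\ +\ \sum_{v\in W}q_v^*(x|_W) \]
in $R(\Gc_W)$. The first two terms on the right lie in $A(C\oplus W)$, because the maps $\psi_v$ are injective. By the uniqueness of the free part, their sum is $s(x|_W)$.
\end{proof}

We can now prove the main result.

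\begin{theorem}\label{thm-main}
Let $X$ be a compact pointed motivic $G$-space.
\begin{enumerate}[\em (i)]
\item The complex $[X,M(\bullet)]$ is exact at $[X,M(n)]$ for all $n\geq1$.
\item For every $x\in[X,\mS_{(p)}]$ the classes $px$ and $x^p-x$ lie in the image of $[X,M(1)]\to[X,\mS_{(p)}]$.
\item If $X$ is a simplicial suspension, then this map is surjective.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) By Proposition~\ref{prop-layers} the complex is the Steinberg complex of $A$. We let $V$ have dimension $n\geq1$. By Proposition~\ref{prop-cycles} it suffices to show that $[v_1,\dots,v_n]\tensor x$ is a boundary for every essential class $x\in A(V)$.

We choose a non-zero vector $u\in V$. The class $q_u^*x$ lies in $R(\{0,\Gamma_u\})$, and $q_0^*(x^{p-1})$ lies in $R(\{0,\Gamma_0\})$. The two lines are different, so the product is a free class
\[ w\ =\ q_u^*x\cdot q_0^*(x^{p-1})\ \in\ A(C\oplus V)\ . \]
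It satisfies $w|_V=x^p$. For a hyperplane $W$ of $V$, the second factor restricts on $C\oplus W$ to $q_0^*((x|_W)^{p-1})=0$. Thus $w|_{C\oplus W}=0$.

We set $y=w-s(x)$. Since $s(x|_W)=s(0)=0$, Proposition~\ref{prop-s} gives
\[ y|_V\ =\ p^nx\qquad\text{and}\qquad y|_{C\oplus W}\ =\ \sum_{v\notin W}\psi_v^*x\ . \]
Proposition~\ref{prop-boundary} finishes the argument.

(ii) We write $I$ for the image, which is a $\mZ_{(p)}$-submodule. For $x\in[X,\mS]=A(0)$, Proposition~\ref{prop-s} says that
\begin{equation}\label{eq-segal}
\tr(s(x))\ =\ x^p-x\ .
\end{equation}
So $I$ contains $x^p-x$. It therefore also contains
\[ ((px)^p-px)-p^p(x^p-x)\ =\ (p^{p-1}-1)\cdot px\ , \]
and hence $px$. Both statements extend to the $p$-localization, because $m^{p-1}\equiv1$ modulo $p$ for $m$ prime to~$p$.

(iii) The reduced diagonal of a suspension is null, so $x^p=0$ and (ii) applies.
\end{proof}

The free scheme $C$ provides a base point of $B_GC$.

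\begin{lemma}\label{lemma-degree}
The restriction of the transfer to the base point is divisible by $p$ in $[\mS,\mS]$.
\end{lemma}
\begin{proof}
By naturality of the Adams isomorphism, the base point corresponds to a composite $\mS\to\Sigma^\infty_+C\to\Sigma^\infty_+EC$ in $\SH^C$. After forgetting the $C$-action, the first map has $p$ components, and the second map adds them up. The components agree by equivariance.
\end{proof}

For the rest of this section, $G$ is trivial and the base is a perfect field $k$ of characteristic different from~$p$. For odd $p$ we replace every $p$-local motivic spectrum by the image of the idempotent $(1+\td{-1})/2$, without changing the notation. This replaces $[X,M(\bullet)]$ by a direct summand, so Theorem~\ref{thm-main} remains true.

We recall the facts that we need. We write $\upi_jY$ for the Nisnevich sheaf associated with $U\mapsto[S^j\sm U_+,Y]$, and we set $\pi_{a,b}Y=[S^{a-b}\sm\mG_m^{\sm b},Y]$. By Morel's connectivity theorem~\cite{Mo1}, suspension spectra and their retracts satisfy $\upi_j=0$ for $j<0$ and $\pi_{a,b}=0$ for $a<b$. Over every field, $[\mS,\mS]$ is the Grothendieck--Witt ring (\cite{Mo2}, see also \cite[Thm.\,10.12]{BH}). The motivic cohomology spectrum $H\mF_p$ is effective, i.e., it lies in the localizing subcategory generated by the smooth schemes~\cite{Vo,Le}. For smooth $U$ the spectrum $\map(U_+,H\mF_p)$ is the discrete group of locally constant $\mF_p$-valued functions. So $\tilde H^0(X;\mF_p)=[X,H\mF_p]$ is the group of pointed maps from $X$ to the constant sheaf~$\mF_p$.

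\begin{theorem}\label{thm-field}
With these conventions the following hold.
\begin{enumerate}[\em (i)]
\item For every compact pointed motivic space $X$ the sequence
\[ \cdots\ \to\ [X,M(1)]\ \to\ [X,M(0)]\ \to\ \tilde H^0(X;\mF_p)\ \to\ 0 \]
is exact.
\item The unit $\mS\to H\mF_p$ extends to an equivalence $\colim_nD(n)\simeq H\mF_p$.
\item The map $\pi_{a,b}D(n)\to\pi_{a,b}D(n+1)$ is zero for all $n\geq0$, $b\geq0$ and $(a,b)\neq(0,0)$.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) A map $B_GC\to\mF_p$ is a compatible family of invariant locally constant functions on the free schemes $U$. The projections $U\longleftarrow U\times C\to C$ show that it is determined by its value at the base point. So Lemma~\ref{lemma-degree} implies that the composite $M(1)\to M(0)\to H\mF_p$ is zero.

The pointed sheaf $\mF_p$ is a wedge of copies of $S^0$, so its tautological cohomology class lifts to stable cohomotopy. Hence $[X,M(0)]\to\tilde H^0(X;\mF_p)$ is surjective.

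It remains to show that every class $x$ in the kernel of this map comes from $M(1)$. We view $[X,\mS_{(p)}]$ as an ideal in the ring $[X_+,\mS_{(p)}]$. It suffices to show that some power of $x$ is divisible by $p$ in this ring. Indeed, then $x^{p^j}\in p\cdot[X,\mS_{(p)}]$ for large $j$, and Theorem~\ref{thm-main}~(ii) applies.

We consider a smooth scheme $U$ with a map to $X$. Over every residue field of $U$, the class $x$ becomes an element of the $p$-local Grothendieck--Witt ring whose rank is divisible by~$p$. Such an element is nilpotent modulo~$p$. For odd $p$ this holds because the relevant factor of the ring is $\mZ_{(p)}$. For $p=2$ the elements $\td{a}-1$ generate the kernel of the rank, and they square to zero modulo~$2$. So the motivic spectrum $(\mS/p)[x^{-1}]$ over $U$ vanishes at all points, and is therefore zero~\cite[Prop.\,B.3]{BH}. Thus $\map(U_+,\mS/p)[x^{-1}]=0$. The space $X$ is a retract of a finite colimit of smooth schemes, and inverting $x$ commutes with finite limits. Hence $\map(X_+,\mS/p)[x^{-1}]=0$. So a power of $x$ maps to zero in $[X_+,\mS/p]$, as required.

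(ii) We have just seen that the unit extends over $D(1)$. For $n\geq2$ the obstruction to extending from $D(n-1)$ to $D(n)$ lies in $[\Sigma^{n-1}M(n),H\mF_p]$. This group is zero, since $M(n)$ is a retract of a localized suspension spectrum. So we obtain a map from $D=\colim D(n)$ to $H\mF_p$.

The tower gives a spectral sequence of sheaves
\[ E^1_{n,j}\ =\ \upi_jM(n)\ \Longrightarrow\ \upi_{n+j}D\ , \]
which lies in the first quadrant by connectivity. We apply (i) to $X=S^j\sm U_+$ and sheafify. This shows that the $E^2$-term is the constant sheaf $\mF_p$ in bidegree $(0,0)$. Hence $D\to H\mF_p$ is an isomorphism on all sheaves $\upi_j$, and so an equivalence on $\map(U_+,-)$ for all smooth $U$. Both spectra are effective, so the map is an equivalence.

(iii) We fix $b\geq0$. For every $a$, the complex $\pi_{a,b}M(\bullet)$ is exact in positive degrees. This follows from (i) if $a\geq b$, and the complex is zero otherwise.

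We let $x\in\pi_{a,b}D(m)$ with $1\leq m\leq n$. Its image in $\pi_{a-m,b}M(m)$ is a cycle, hence the image of a class $y\in\pi_{a-m,b}M(m+1)$. We let $x'\in\pi_{a,b}D(m)$ be the image of $y$ under the attaching map. Then $x'$ vanishes in $D(m+1)$, and $x-x'$ lifts to $D(m-1)$. By induction, the image of $\pi_{a,b}D(n)$ in $\pi_{a,b}D(n+1)$ equals the image of $\pi_{a,b}D(0)$. For $(a,b)\neq(0,0)$ the map $\pi_{a,b}M(1)\to\pi_{a,b}D(0)$ is surjective, by (i) or by connectivity. So this group vanishes already in $D(1)$.
\end{proof}

\section{Examples}

We close with the integral form of the first step of the resolution, and with the topological version of the theorem.

\begin{eg}[The Kahn--Priddy theorem]\label{eg-KP}
We return to arbitrary $G$ and $S$, and we do not localize. The base point splits $\Sigma^\infty_+B_GC$ as $\mS\vee\Sigma^\infty B_GC$. The {\em reduced transfer} is the restriction of the transfer to the second summand. We claim:

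{\em If $X$ is a simplicial suspension, then every $p$-primary torsion class in $[X,\mS]$ factors through the reduced transfer.}

The operation $s:[X,\mS]\to[X,B_GC_+]$ is natural in $X$, and the addition in both groups is induced by the pinch map of $X$. So $s$ is additive. By \eqref{eq-segal} it satisfies $\tr(s(x))=-x$. By Lemma~\ref{lemma-degree}, the base point component of $s(x)$ contributes $p\,\theta(x)$ to this transfer, for an additive endomorphism $\theta$ of $[X,\mS]$. Hence $x+p\,\theta(x)$ factors through the reduced transfer for every~$x$. On the $p$-primary torsion subgroup the geometric series for the inverse of $1+p\theta$ terminates on each element. So $1+p\theta$ is an automorphism of this subgroup, which proves the claim.

Over a perfect field, and for trivial $G$, the groups $\pi_{a,b}(\mS)$ are torsion for $a>b\geq0$. This follows from the description of the rational sphere spectrum by motivic cohomology and Witt sheaves~\cite{CD,ALP}. So the reduced transfer induces a surjection
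\[ \pi_{a,b}(\Sigma^\infty B_GC)_{(p)}\ \to\ \pi_{a,b}(\mS)_{(p)}\qquad\text{for all }a>b\geq0\ . \]
\end{eg}

\begin{eg}[Compact Lie groups]\label{eg-global}
Now we let $G$ be a compact Lie group, $\Hc^V$ the $\infty$-category of $(G\times V)$-spaces, and $\SH^V$ that of genuine $(G\times V)$-spectra. We let $E\Fc$ be the universal space for the closed subgroups whose intersection with $V$ lies in $\Fc$. Properties (A), (B) and (C) are classical~\cite[Ch.\,II]{LMS}.

For a finite based $G$-CW complex $X$, a class in $A(V)$ is represented by an equivariant map $S^U\sm X\to S^U\sm EV_+$, for a representation $U$ of $G\times V$. We take its $p$-th smash power and precompose with the diagonal of $X$. This defines an operation $P$ that satisfies $P(0)=0$ and \eqref{eq-P}, which is all that we used of~(D). So Theorem~\ref{thm-main} holds, with the same proof, for all compact Lie groups. For the trivial group we recover the mod~$p$ theorem of Kuhn and Priddy.

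For $X=S^0$ and varying $G$, the groups $A(V)=\pi_0^G(\Sigma^\infty_+B_GV)$ form the global functor represented by $V$, see~\cite[Sec.\,2]{Sch}. Restriction in $V$ commutes with restrictions and transfers in $G$. So the Steinberg complex is a complex of projective $p$-local global functors, and its term in degree zero is the Burnside ring global functor $\mathbb A_{(p)}$. The first differential sends the universal class to $\tr_e^C(1)$. We conclude that
\[ \cdots\ \to\ K_2(A)\ \to\ K_1(A)\ \to\ \mathbb A_{(p)}\ \to\ \mathbb A_{(p)}/\td{\tr_e^C(1)}\ \to\ 0 \]
is a projective resolution of global functors on all compact Lie groups. Modulo $p$ and up to sign, the class $\tr_e^C(1)$ is the restriction to $C$ of Schwede's class $t_p=p-\tr_{\Sigma_{p-1}}^{\Sigma_p}(1)$. So the Steinberg modules supply all higher syzygies of this relation.
\end{eg}

\end{document}
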